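\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\tp}{\tilde\phi}
\newcommand{\uu}{\underline{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Landau damping near a plasma sheath]{Landau damping near a kinetic plasma sheath in the half space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vlasov-Poisson system, sheath, Bohm criterion, Landau damping, convergence rate}

\begin{abstract}
We consider the Vlasov-Poisson system for ions in a three-dimensional half space with an absorbing wall. We prove that the sheath generated by a Penrose stable incoming distribution is asymptotically stable under small localized perturbations. Up to logarithmic factors, the field and the density converge at the free transport rate $t^{-3}$. The sheath may contain arbitrarily slow ions, and the perturbation may contain ions of all velocities, including those that escape from the wall. The result holds for small wall potentials, for large ones in an explicit range, and for every wall potential at which the linearized problem has no growing or neutral mode. For log-concave distributions that are positive at all incoming velocities, the Penrose condition is equivalent to the strict kinetic Bohm criterion. The proof combines exponentially weighted estimates for the response of the boundary layer with dispersive estimates along characteristics.
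\end{abstract}

\maketitle

\section{Introduction}

A wall in contact with a plasma charges negatively and is screened by a thin layer of positive charge, called the sheath. Such a layer can exist only if the ions reach it fast enough, a requirement known as the Bohm criterion, cf.~\cite{Riemann}. In fluid models this criterion makes all waves travel toward the wall, which is why the sheath is stable. In a kinetic model it restricts only an average of the ion velocities. Some ions may be arbitrarily slow, and a small disturbance can send them away from the wall.

We study the stability of the sheath in the presence of such ions. Let $\Omega=\{x=(x_1,x')\in\R^3:x_1>0\}$. With Boltzmann electrons, the ion distribution $f(t,x,\xi)$, $\xi=(\xi_1,\xi')\in\R^3$, and the electrostatic potential $-\phi(t,x)$ satisfy
\begin{equation}\label{VP}
\left\{\begin{aligned}
&\partial_tf+\xi\cdot\nabla f+\nabla\phi\cdot\nabla_\xi f=0,\\
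&\Delta\phi=\int f\,d\xi-e^{-\phi}.
\end{aligned}\right.
\end{equation}
The wall absorbs the ions and is held at a fixed potential:
\begin{equation}\label{BC}
\left\{\begin{aligned}
&f|_{t=0}=f_0,\qquad f|_{x_1=0,\ \xi_1>0}=0,\qquad \phi|_{x_1=0}=\phi_b>0,\\
&(f,\phi)\to(\mu(\xi),0)\quad\text{as }x_1\to\infty.
\end{aligned}\right.
\end{equation}
By a solution we mean a pair for which $\jb{\xi}^4(|f|+|\nabla_{x,\xi}f|)$ and $\|\phi(t)\|_{W^{2,\infty}}$ are bounded on bounded time intervals, and \eqref{VP} holds almost everywhere.

We always assume that the incoming distribution satisfies
\begin{equation}\label{H1}
\mu\in\mathcal S(\R^3),\qquad \mu\ge0,\qquad \int\mu\,d\xi=1,\qquad \mu=0\ \text{ for }\xi_1\ge0.
\end{equation}
The last two conditions are necessary for a sheath to exist \cite{ST}. We also assume the Penrose condition for screened interactions:
\begin{equation}\label{H2}
Z(z,\omega):=\int_0^\infty e^{-z\tau}\tau\hat\mu(\tau\omega)\,d\tau\notin(-\infty,-1]
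\qquad(\re z\ge0,\ \omega\in\mathbb S^2),
\end{equation}
where $\hat\mu(k)=\int e^{-ik\cdot\xi}\mu\,d\xi$. At $(z,\omega)=(0,e_1)$ it is the strict {\it kinetic Bohm criterion}
\begin{equation}\label{Bohm}
B:=\int\xi_1^{-2}\mu(\xi)\,d\xi<1.
\end{equation}
Conversely, \eqref{Bohm} implies \eqref{H2} if $\mu$ is positive and log-concave on $\{\xi_1<0\}$; see Lemma \ref{logc}. An example is
\[
\mu(\xi)=C\exp\Big(\frac1{\xi_1}-\frac{|\xi+Me_1|^2}{2T}\Big)\mathbf 1_{\xi_1<0},
\]
for which $B\to0$ as $M\to\infty$. No sheath exists if $B>1$, cf.~\cite{Riemann,ST}.

The stationary solution was constructed by Suzuki-Takayama \cite{ST}. We use it in the following form, which is verified in the Appendix.

\begin{proposition}\label{sheath}
Assume \eqref{H1} and \eqref{Bohm}. For each $\phi_b>0$ there is a smooth stationary solution $(\tilde f,\tp)$, independent of $x'$, with
\[
\tilde f(x_1,\xi)=\mu\Big(-\sqrt{\xi_1^2-2\tp(x_1)},\,\xi'\Big)\mathbf 1_{\xi_1<-\sqrt{2\tp(x_1)}}
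\]
and
\begin{equation}\label{prof}
0<c\tp\le-\tp'\le C\tp,\qquad c\tp\le\tp''\le C\tp.
\end{equation}
The constants depend only on $\mu$ and an upper bound for $\phi_b$.
\end{proposition}

We write the perturbation as
\[
g=f-\tilde f,\qquad \sigma=\phi-\tp,\qquad \rho=\int g\,d\xi.
\]
The initial perturbation $g_0=f_0-\tilde f$ is assumed to be Lipschitz, with
\begin{equation}\label{data}
|g_0|\le\eps\jb{x}^{-4}\jb{\xi}^{-4},\qquad |\nabla_{x,\xi}g_0|\le\jb{\xi}^{-4},\qquad g_0|_{x_1=0,\ \xi_1\ge0}=0.
\end{equation}
Decay is measured with the Poisson kernel $p_\tau(x)=\pi^{-2}\tau(\tau^2+|x|^2)^{-2}$. We set
\[
P(t,x)=p_{1+t}(x)\le(1+t)^{-3},\qquad L(t)=\log(e+t).
\]

\begin{theorem}[Asymptotic stability]\label{thm1}
Assume \eqref{H1} and \eqref{H2}. There is $\phi_*=\phi_*(\mu)>0$ with the following property. Suppose that
\begin{equation}\label{range}
\text{either}\quad \phi_b\le\phi_*\qquad\text{or}\quad B\max\{1,\phi_b\}\le\tfrac1{10}.
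\end{equation}
Then there are positive constants $\eps_0,c,C$ such that, if \eqref{data} holds with $0<\eps\le\eps_0$, the problem \eqref{VP}--\eqref{BC} has a unique global solution. It satisfies
\begin{gather}
|\nabla\sigma|\le C\eps\,(1+L^2e^{-cx_1})P,\qquad |\sigma|+|\rho|\le C\eps L^2P,\label{dec1}\\
\int|g|\,d\xi\le C\eps(1+t)L^2P,\qquad \|g(t)\|_{L^2\cap L^\infty(\Omega\times\R^3)}\le C\eps.\label{dec2}
\end{gather}
\end{theorem}

The restriction \eqref{range} concerns only the linearized problem. Let $(X^0,V^0)(s)$ be the characteristic of the field $\nabla\tp$ that passes through $(x,\xi)$ at time $t$. The linearized density response to a potential $\sigma$ is
\begin{equation}\label{defK}
K\sigma(t,x)=-\int_{-\infty}^t\int(\nabla\sigma\cdot\nabla_\xi\tilde f)(s,X^0(s),V^0(s))\,d\xi ds,
\end{equation}
where the integrand is zero outside $\overline\Omega$. Functions given for $t\ge0$ are always extended by zero to $t<0$. Put
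\[
A=e^{-\tp}-\Delta,\qquad \CL=A+K.
\]
A {\it mode} is a nonzero solution of $\CL\sigma=0$, $t\in\R$, of the form $e^{\lambda t+i\eta\cdot x'}\psi(x_1)$, where $\re\lambda\ge0$, $\eta\in\R^2$, $\psi(0)=0$, and $e^{\beta x_1}\psi\in H^2(\R_+)$ for some $\beta>0$.

\begin{theorem}[Arbitrary wall potential]\label{thm2}
Assume \eqref{H1} and \eqref{H2}, and let $\phi_b>0$. If there is no mode, then the conclusions of Theorem \ref{thm1} hold.
\end{theorem}

We now describe the earlier work and the main points of the proof. For the Euler-Poisson system, the stability of small sheaths was proved by energy estimates with weights growing in $x_1$; see Suzuki \cite{Suzuki}, Nishibata-Ohnawa-Suzuki \cite{NOS} and, with variable temperature, Duan-Yin-Zhu \cite{DYZ}.

The closest kinetic result is due to Suzuki-Takayama-Zhang \cite{STZ}. They work on the half line, with small $\phi_b$ and a cut-off Maxwellian that is either very cold or very fast. They prove exponential stability when both $\mu$ and $f_0$ are supported in $\{\xi_1\le-c\}$ for some $c>0$. They also prove instability, in the same exponentially weighted norm, for perturbations containing ions with $\xi_1>0$. On a bounded interval, where all stationary trajectories leave within a fixed time, Badsi \cite{Badsi} obtained exponential stability estimates for sufficiently small equilibria. He observed there that no analogue of Landau damping was known for inhomogeneous equilibria in the presence of a boundary. For homogeneous equilibria in $\R^3$ with screened interactions, Landau damping is due to Bedrossian-Masmoudi-Mouhot \cite{BMM}; see also Han-Kwan-Nguyen-Rousset \cite{HNR} and, for Boltzmann electrons, Huang-Nguyen-Xu \cite{HNX}.

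Theorem \ref{thm1} provides such an analogue. It needs no gap between the support of $\mu$ and $\{\xi_1=0\}$, no restriction on the velocities in $g_0$, and no exponential localization. In particular, ions that leave the wall do not destabilize the sheath in three dimensions, although they make exponentially weighted norms grow. We do not treat the marginal case $B=1$, nor perturbations independent of $x'$.

There are three points in the proof. First, the linearized solution is split into a whole-space part, estimated by the kernel method of \cite{HNR}, and a layer part. The operator $K$ carries information only toward the wall, so the exponential weights of \cite{Suzuki,NOS,DYZ,STZ} still apply to the layer part, though they cannot be applied to $g$. Second, the convexity of $\tp$ gives the free dispersive estimate for all trajectories, including those that turn back. Third, the quadratic terms are critical and would produce a logarithmic divergence from early times. This divergence is absent because an ion of the sheath that is disturbed early is absorbed early, unless it is very slow.

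Section 2 treats the linearized problem. Section 3 contains the nonlinear estimates and the proofs of the two theorems. Some elementary facts are collected in the Appendix.

\medskip
\noindent{\it Notations.} The constants $c,C>0$ may depend on $\mu$ and $\phi_b$. We write $\jb{x}=(1+|x|^2)^{1/2}$, $\nabla'=\nabla_{x'}$ and $\uu=\min\{u,1\}$. For $u>0$ we put
\[
F(u,\xi')=\mu(-u,\xi'),\qquad w(y)=w(y,u)=\sqrt{u^2+2\tp(y)}.
\]
By \eqref{H1}, every derivative of $F$ is $O(\uu^N\jb{u,\xi'}^{-N})$ for all $N$. With $\Omega_x=\{y\in\Omega:|y-x|<1\}$, we set
\[
[\sigma](t,x)=\|\nabla\sigma(t)\|_{W^{1,4}(\Omega_x)}.
\]
This quantity controls the $C^{1/4}(\Omega_x)$ norm of $\nabla\sigma(t)$. We freely use the local $W^{2,4}$ estimates for the Laplacian \cite[Chapter 9]{GT} and the semigroup identity
\begin{equation}\label{semi}
p_{t-s}*P(s)=P(t).
\end{equation}

\section{Estimates for the linearized problem}

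Let $A^{-1}$ denote the inverse of $A$ with zero Dirichlet data. By the maximum principle, its Green function is at most $\exp(-e^{-\phi_b/2}|x-y|)/(4\pi|x-y|)$. Together with elliptic estimates and \eqref{defK}, this gives
\begin{equation}\label{volt}
\|A^{-1}R\|_{W^{1,\infty}}\le C\|R\|_\infty,\qquad \|K\sigma(t)\|_\infty\le C\int_0^t\|\nabla\sigma(s)\|_\infty\,ds.
\end{equation}
Hence, for bounded $R$, the Volterra equation $\sigma=A^{-1}(R-K\sigma)$ has a unique solution that is bounded in $W^{1,\infty}(\Omega)$ locally in $t\ge0$. We denote it by $\CG R$. If $R$ is continuous, so are $\CG R$ and $\nabla\CG R$. This section proves the following two statements.

\begin{proposition}\label{lin}
Suppose that there is no mode. There is $\beta>0$ such that, if $|R|\le P$, then $\sigma=\CG R$ satisfies
\[
|\sigma|+|K\sigma|\le CL^2P,\qquad [\sigma]\le C(1+\Lambda)P,\qquad\text{where }\ \Lambda:=L^2e^{-\beta x_1/2}.
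\]
\end{proposition}

\begin{proposition}\label{nomode}
There is $\phi_*=\phi_*(\mu)>0$ such that no mode exists under \eqref{range}.
\end{proposition}

In \eqref{defK}, use $\tau=t-s$ and $u=(\xi_1^2-2\tp(x_1))^{1/2}$ as variables. Let $Q=Q(\tau;x_1,u)$ solve $\partial_\tau Q=w(Q)$, $Q(0)=x_1$, and let $b=u/w(x_1)$. Then
\begin{equation}\label{Kform}
K\sigma=\int_0^\infty\!\!\int\Big(\frac{w(Q)}{w(x_1)}\,\partial_uF\,\partial_1\sigma-b\,\nabla_{\xi'}F\cdot\nabla'\sigma\Big)\,du\,d\xi'd\tau,
\end{equation}
with $\nabla\sigma$ evaluated at $(t-\tau,Q,x'-\tau\xi')$. Let $K_0$ be the same operator with $\tp=0$. It is defined on all of $\R^3$, and $K_0\sigma(t,x)$ involves only points $y$ with $y_1\ge x_1$. We set
\[
\CL_0=1-\Delta+K_0,\qquad \CV=\CL-\CL_0=e^{-\tp}-1+K-K_0.
\]

\begin{lemma}\label{lemK}
{\rm(i)} For all $\beta>0$ and $N$, the operator $e^{\beta x_1}\nabla\sigma\mapsto e^{\beta x_1}K\sigma$ has an integral kernel bounded by $k_N(t-s,x-y)$, where
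\[
k_N(\tau,z)=C_{N,\beta}\,\tau^{-3}\jb{z/\tau}^{-N}\jb{\tau}^{-N}\mathbf 1_{\tau>0}.
\]

{\rm(ii)} Let $\sigma^*(t,x)$ be the norm of $(\sigma,\nabla\sigma)(t,\cdot,x')$ in $C^{1/4}([x_1,\infty))$. Then
\[
|K_0\sigma|+\tp(x_1)^{-1/4}|\CV\sigma|\le C\sigma^*+C\int_0^\infty\!\!\int_{\xi_1<0}\frac{\min\{1,|\xi_1|\}}{\jb{\tau}\jb{\xi}^4}\,\sigma^*(t-\tau,x-\tau\xi)\,d\xi d\tau.
\]
The constants are uniform for bounded $\phi_b$.
\end{lemma}

\begin{proof}
Write $\varphi=\tp(x_1)$. We have $u\tau\le Q-x_1\le(u+C)\tau$ and, by \eqref{prof}, $\tp(Q)\le\varphi e^{-cu\tau}$. Since $w(Q)-u\le\tp(Q)/u$, it follows that
\begin{equation}\label{Qdiff}
0\le Q-x_1-u\tau\le C\varphi u^{-2}.
\end{equation}
Differentiating $\tau=\int_{x_1}^Qdy/w(y)$ gives
\begin{equation}\label{Qder}
\partial_{x_1}Q=\frac{w(Q)}{w(x_1)},\qquad \partial_uQ=\tau\theta\,\frac{w(Q)}u,\qquad \theta:=\frac1\tau\int_0^\tau\frac{u^2\,d\tau'}{w(Q(\tau'))^2}\ge c\,\uu^2.
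\end{equation}
For (i), change variables to $y=(Q,x'-\tau\xi')$ in \eqref{Kform}. The Jacobian is at least $c\tau^3\uu^2$. The bound follows from the decay of $F$, since $\jb{(x-y)/\tau}\le C\jb{u,\xi'}$ and $\uu^Ne^{-\beta u\tau}\le C\jb{\tau}^{-N}$.

For (ii), we have
\begin{equation}\label{coef}
|1-b|+|1-\theta|+\Big|1-\frac{w(Q)}{w(x_1)}\Big|\le C\varphi u^{-2},\qquad |\partial_ub|+|\partial_u\theta|\le C\varphi u^{-3}.
\end{equation}
The bound for $\partial_u\theta$ follows from $u\tau e^{-cu\tau}\le C$ and
\[
\partial_u\frac{u^2}{w(Q)^2}=\frac{4u\tp(Q)-2u^2\tp'(Q)\partial_uQ}{w(Q)^4}.
\]
For $\tau\le1$ we use \eqref{Kform} as it stands. For $\tau\ge1$ we integrate by parts in $(u,\xi')$, using \eqref{Qder}. The integrand becomes
\[
-\frac1\tau\Big(\partial_u\Big(\frac b\theta\,\partial_uF\Big)+b\,\Delta_{\xi'}F\Big)\,\sigma(t-\tau,Q,x'-\tau\xi').
\]
Taking $\tp=0$ gives the bound for $K_0$. By \eqref{coef}, in both ranges of $\tau$ the coefficients of $K$ and $K_0$ differ by $O(\varphi\jb{\tau}^{-1}\uu^N\jb{u,\xi'}^{-N})$. By \eqref{Qdiff}, replacing $Q$ with $x_1+u\tau$ changes $(\sigma,\nabla\sigma)$ by at most $C\varphi^{1/4}u^{-1/2}\sigma^*(t-\tau,x_1+u\tau,x'-\tau\xi')$. This proves (ii).
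\end{proof}

The next lemma gives the whole-space part. It is important that its gradient carries no logarithm.

\begin{lemma}\label{bulk}
If $|R|\le P$, there is a solution of $\CL_0\sigma_0=R$ in $\Omega$ with
\[
|\sigma_0|\le CLP,\qquad [\sigma_0]\le CP.
\]
Its trace $h=\sigma_0|_{x_1=0}$ satisfies $|\partial_{x'}^\alpha h|\le CLP(t,0,x')$ for $|\alpha|\le2$.
\end{lemma}

\begin{proof}
The Laplace-Fourier symbol of $\CL_0$ on $\R^3$ is $D=\jb{k}^2+Z(\lambda/|k|,k/|k|)$. Integration by parts in \eqref{H2} gives $|\partial_z^j\partial_\omega^\alpha Z|\le C\jb{z}^{-2-j}$. Hence \eqref{H2} and compactness imply $|D|\ge c\jb{k}^2$ for $\re\lambda\ge0$.

Write $1/D=\jb{k}^{-2}+\hat H$. By the Paley-Wiener theorem, the kernel $H(t,x)$ is supported in $t\ge0$. On $\re\lambda=0$,
\[
|\partial_\lambda^j\partial_k^\alpha\hat H|\le C|k|^{-j-|\alpha|}\jb{k}^{-4}\jb{\lambda/|k|}^{-2}.
\]
With $r=t+|x|$, the dyadic piece $|k|\sim\nu$ therefore satisfies $|\partial_x^\alpha H_\nu|\le C\nu^{4+|\alpha|}\jb{\nu}^{-4}\jb{\nu r}^{-N}$. Summing over $\nu$, we obtain for $|\alpha|\le2$
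\[
|\partial_x^\alpha H|\le Cr^{-3}\quad(r\le1),\qquad |\partial_x^\alpha H|\le Cr^{-4-|\alpha|}\le C\jb{t}^{-1-|\alpha|}P\quad(r\ge1).
\]
Extend $R$ to be odd in $x_1$, and let $Y=e^{-|x|}/(4\pi|x|)$. Set $\sigma_0=Y*_xR+H*_{t,x}R$. The first term has zero trace, and its $W^{2,4}(\Omega_x)$ norm is at most $CP$. For the second term, $r^{-3}$ is locally integrable in $\R^{1+3}$, so \eqref{semi} gives
\[
|\partial_x^\alpha H*R|\le CP\Big(1+\int_0^t\jb{\tau}^{-1-|\alpha|}d\tau\Big),\qquad|\alpha|\le2.
\]
The lemma follows.
\end{proof}

For the layer part we use the spaces
\[
L^2_\beta=\{\psi:\|\psi\|_\beta:=\|e^{\beta x_1}\psi\|_{L^2(\R_+)}<\infty\},\qquad
H_\beta=\{\psi:e^{\beta x_1}\psi\in H^2,\ \psi(0)=0\}.
\]
For $\re\lambda\ge0$ and $\eta\in\R^2$, a hat denotes the operator induced on $\psi$ by $\sigma=e^{\lambda t+i\eta\cdot x'}\psi$. Thus $\hat\nabla=(\partial_1,i\eta)$. By Lemma \ref{lemK}(i) and Young's inequality, $\hat K$ is smooth in $(\lambda,\eta)$ and holomorphic for $\re\lambda>0$, with
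\begin{equation}\label{Khat}
\|\partial_{\lambda,\eta}^\alpha\hat K\psi\|_\beta\le C_{\alpha,\beta}\big(\|\psi'\|_\beta+\jb{\eta}\|\psi\|_\beta\big).
\end{equation}
For $\re\zeta>0$ we have $\hat\CL_0e^{-\zeta x_1}=d(\zeta)e^{-\zeta x_1}$, where
\begin{equation}\label{defd}
d(\zeta)=1+(|\eta|^2-\zeta^2)(1+I),\qquad I=\int\frac{F\,du\,d\xi'}{(\lambda+i\eta\cdot\xi'+\zeta u)^2}.
\end{equation}

\begin{lemma}\label{root}
The function $d$ has exactly one zero $\kappa=\kappa(\lambda,\eta)$ in $\re\zeta>0$, and $\kappa_*:=\inf\re\kappa\in(0,1)$. If $0<\beta<\re\kappa$, then $\hat\CL_0:H_\beta\to L^2_\beta$ is invertible. If $\beta<\kappa_*$, the inverse is bounded uniformly in $\lambda$ and in bounded $\eta$.
\end{lemma}

\begin{proof}
Write $I=\int_0^\infty\tau e^{-\lambda\tau}\Theta(\tau\zeta,\tau\eta)\,d\tau$, where $\Theta(\zeta,\eta)=\int Fe^{-\zeta u-i\eta\cdot\xi'}du\,d\xi'$. Since $F$ is flat at $u=0$, the function $\Theta$ and its derivatives decay rapidly on $\{\re\zeta\ge0\}\times\R^2$. Estimating directly, and also after two integrations by parts in $\tau$, we get
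\begin{equation}\label{Ibound}
|I|\le C(|\lambda|^2+|\zeta|^2+|\eta|^2)^{-1}.
\end{equation}

Let $(\lambda,\eta)\ne0$. Then $d$ is continuous up to $\re\zeta=0$. Replace $I$ by $\vartheta I$ with $0\le\vartheta\le1$. At $\zeta=-ik_1$, with $k=(k_1,\eta)$, the resulting function equals $\jb{k}^2+\vartheta Z$ if $k\ne0$, and $1$ if $k=0$. This is nonzero by \eqref{H2}. By \eqref{Ibound} there are no zeros with $|\zeta|$ large. The argument principle now gives exactly one zero, which is simple. For $(\lambda,\eta)=0$ we have $d=1-B-\zeta^2$, and the same conclusion holds.

By Hurwitz's theorem, $\kappa$ is continuous. By \eqref{defd} and \eqref{Ibound}, $\kappa^2-\jb{\eta}^2\to0$ as $|(\lambda,\eta)|\to\infty$. Hence $0<\kappa_*\le\sqrt{1-B}$.

To solve $\hat\CL_0\psi=S$, extend $S$ by zero and divide its transform $\int Se^{\zeta x_1}dx_1$ by $d$ on the line $\re\zeta=\beta$, where $|d|\ge c\jb{\zeta}^2$. Then subtract a multiple of $e^{-\kappa x_1}$ to meet the boundary condition.

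Suppose next that $\hat\CL_0\psi=0$, and extend $\psi$ by zero. On the whole line, $\hat\CL_0\psi$ is a multiple of the Dirac mass at $0$ plus a function in $e^{-\beta x_1}L^2$ supported in $x_1\le0$. So the transform of $\psi$ is $c'/(\kappa-\zeta)$ plus a function in the Hardy space of $\re\zeta>\beta$. By the Paley-Wiener theorem, $\psi=c'e^{-\kappa x_1}$ for $x_1>0$. The condition $\psi(0)=0$ gives $\psi=0$.

Finally, for bounded $\eta$, the operator $\hat\CL_0$ is norm continuous in $(\lambda,\eta)$. By \eqref{Ibound} it tends, as $|\lambda|\to\infty$, to $\jb{\eta}^2-\partial_1^2$, which is invertible because $\beta<1$. Compactness gives the uniform bound.
\end{proof}

Choose $a>0$ with $\tp\le\phi_be^{-8ax_1}$. By Lemma \ref{lemK}(ii), for every $\beta>0$,
\begin{equation}\label{Vhat}
|\hat\CV\psi(x_1)|\le C_\beta\jb{\eta}\,\phi_b^{1/4}e^{-(\beta+2a)x_1}\|e^{\beta x_1}\psi\|_{C^{1,1/4}(\R_+)}.
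\end{equation}
In particular $\hat\CV$ maps $H_\beta$ into $L^2_{\beta+a}$. A mode satisfies $\hat\CL_0\psi=-\hat\CV\psi$. Applying Lemma \ref{root} finitely many times, we conclude that
\begin{equation}\label{boot}
\text{every mode belongs to $H_\beta$ for all $0<\beta<\re\kappa(\lambda,\eta)$.}
\end{equation}
We now fix $\beta$ with $0<2\beta<\min\{a,\kappa_*,e^{-\phi_b/2}\}$.

\begin{lemma}\label{res}
If there is no mode, then $\hat\CL:H_\beta\to L^2_\beta$ is invertible for all $\re\lambda\ge0$ and $\eta\in\R^2$. The operator $\hat\nabla\hat\CL^{-1}$ and all its derivatives in $(\lambda,\eta)$ are uniformly bounded on $L^2_\beta$.
\end{lemma}

\begin{proof}
Give $H_\beta$ the norm $\sum_{j\le2}\jb{\eta}^{2-j}\|\partial_1^j\psi\|_\beta$. By \eqref{Khat}, $\hat\CL$ differs from $|\eta|^2-\partial_1^2$ by an operator of norm $O(\jb{\eta}^{-1})$. So it has a uniformly bounded inverse for $|\eta|\ge\eta_0$, with $\eta_0$ large.

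We claim that $\hat\CL$ is uniformly bounded below for $|\eta|\le\eta_0$. Otherwise there are unit vectors $\psi_n$ with $\hat\CL(\lambda_n,\eta_n)\psi_n\to0$. We may assume that $\eta_n\to\eta$ and $\psi_n\rightharpoonup\psi$ in $H_\beta$. Then $e^{\beta x_1/2}(\psi_n-\psi)\to0$ in $C^{1,1/4}\cap H^1$. If $\psi=0$, then \eqref{Vhat} with $\beta/2$ gives $\hat\CV\psi_n\to0$ in $L^2_\beta$, which contradicts Lemma \ref{root}. Thus $\psi\neq0$.

If a subsequence of $\lambda_n$ converges, then $\psi$ defines a mode. If $|\lambda_n|\to\infty$, then $\hat K\psi_n\to0$ in distributions, by \eqref{Khat} with $\beta/2$ and the Riemann-Lebesgue lemma. In that case $(|\eta|^2+e^{-\tp}-\partial_1^2)\psi=0$, so $\psi=0$. Both cases are impossible, and the claim follows.

The method of continuity gives invertibility for all $(\lambda,\eta)$. By \eqref{Khat}, all derivatives of $\hat\CL$ are uniformly bounded in the chosen norm. Hence so are those of its inverse.
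\end{proof}

\begin{lemma}\label{layer}
Suppose that there is no mode, and let $m(t,x')=L^2P(t,0,x')$. If $|S|\le me^{-2\beta x_1}$, then $\sigma=\CG S$ satisfies $|\sigma|+[\sigma]+|K\sigma|\le Cme^{-\beta x_1}$.
\end{lemma}

\begin{proof}
For $z,\bar z\in\R_+\times\R^2$ we have $m(z)\le C\jb{z-\bar z}^6m(\bar z)$. So the bound on the Green function of $A$ gives, for $\beta'\in\{\beta,2\beta\}$,
\begin{equation}\label{Aw}
|R|\le me^{-\beta'x_1}\quad\Longrightarrow\quad\|A^{-1}R\|_{W^{2,4}(\Omega_x)}\le Cme^{-\beta'x_1}.
\end{equation}
By \eqref{Aw} and Lemma \ref{lemK}(i), the Volterra iteration gives $|\sigma|+|\nabla\sigma|\le Ce^{\nu t}me^{-2\beta x_1}$ for some large $\nu$. Hence the Laplace-Fourier transform of $\nabla\sigma$ in $(t,x')$ is $\hat\nabla\hat\CL^{-1}\hat S$ for $\re\lambda>\nu$. This multiplier is bounded and holomorphic in $\re\lambda>0$, and $S\in L^2_{t,x'}L^2_\beta$. By the Paley-Wiener theorem, the formula also holds on $\re\lambda=0$.

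Suppose that a source is supported in a unit cube of the variables $z=(t,x')$ centered at $z_0$. By Lemma \ref{res} and Plancherel's theorem, its $L^2_zL^2_\beta$ norm controls that of $\jb{z-z_0}^N\nabla\sigma$, for every $N$. Splitting $S$ into cubes, we obtain
\begin{equation}\label{uloc}
\int_{|\bar z-z|\le1}\|\nabla\sigma(\bar z)\|_\beta^2\,d\bar z\le Cm(z)^2.
\end{equation}

Let $M_T$ be the supremum of $e^{\beta x_1}|\nabla\sigma|/m$ over $t\le T$, which is finite. Split the kernel in Lemma \ref{lemK}(i) at $\tau=\tau_0\le1$. For $\tau\ge\tau_0$ it is at most $C_{\tau_0}\jb{\tau,x-y}^{-N}$, so \eqref{uloc} applies. Thus
\[
e^{\beta x_1}|K\sigma|\le(C\tau_0M_T+C_{\tau_0})\,m\qquad(t\le T).
\]
Now \eqref{Aw} gives $M_T\le C\tau_0M_T+C_{\tau_0}$. Taking $\tau_0$ small bounds $M_T$ independently of $T$. A last application of \eqref{Aw} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
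Take $\sigma_0$ and $h$ from Lemma \ref{bulk}. Since $\sigma_0^*\le CLP$, Lemma \ref{lemK}(ii) and \eqref{semi} give
\[
|K_0\sigma_0|\le CL^2P,\qquad |\CV\sigma_0|\le C\tp^{1/4}L^2P.
\]
By Lemma \ref{lemK}(i), $|K(he^{-x_1})|\le Cme^{-2\beta x_1}$. Therefore $S=\CL(he^{-x_1})-\CV\sigma_0$ satisfies $|S|\le Cme^{-2\beta x_1}$. By uniqueness,
\[
\CG R=\sigma_0-he^{-x_1}+\CG S.
\]
The proposition follows from Lemma \ref{layer}, because $me^{-\beta x_1}\le C\Lambda P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nomode}]
For $\phi_b\le1$, the numbers $a,\beta,\eta_0$ can be chosen to depend only on $\mu$. For $|\eta|\ge\eta_0$, the operator $\hat\CL$ is invertible on $H_\beta$ by the first step in the proof of Lemma \ref{res}. For $|\eta|\le\eta_0$ it is invertible when $\phi_b$ is small, by Lemma \ref{root} and \eqref{Vhat}. In view of \eqref{boot}, there is then no mode.

Now assume $B\max\{1,\phi_b\}\le1/10$, and in the rest of this proof take $\beta=\sqrt{2B}$. On $\re\zeta=\beta$ we have $|I|\le B/\beta^2=1/2$ and $\re(|\eta|^2-\zeta^2)\ge-1/5$. Hence $|(|\eta|^2-\zeta^2)I|<|1+|\eta|^2-\zeta^2|$ on this line. By \eqref{Ibound}, the same holds on large arcs. Rouch\'e's theorem gives $\re\kappa>\beta$, so any mode $\psi$ belongs to $H_\beta$.

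Using \eqref{Qder} and integrating by parts in \eqref{Kform}, we find $\hat K\psi=-\hat\nabla\cdot J$, where
\[
J(x_1)=\int_0^\infty\!\!\int e^{-(\lambda+i\eta\cdot\xi')\tau}\,\tau F\,\Big(\frac{\theta w(Q)}u\,\psi'(Q),\ ib\eta\,\psi(Q)\Big)\,du\,d\xi'd\tau.
\]
Since $w$ is decreasing and $w\ge u$, both $\theta w(Q)/u$ and $b$ are at most $1$. Also $\tau\le(Q-x_1)/u$ and $d\tau\le dQ/u$. It follows that
\[
|J(x_1)|\le B\int_{x_1}^\infty(y-x_1)|\hat\nabla\psi(y)|\,dy,\qquad \|J\|_\beta\le\frac B{\beta^2}\|\hat\nabla\psi\|_\beta=\frac12\|\hat\nabla\psi\|_\beta.
\]
Put $v=e^{\beta x_1}\psi$, multiply $\hat\CL\psi=0$ by $e^{2\beta x_1}\bar\psi$, and integrate. Since $\|v'\pm\beta v\|_{L^2}^2=\|v'\|_{L^2}^2+\beta^2\|v\|_{L^2}^2$, the real part gives
\begin{equation}\label{energy}
\frac12\int|v'|^2+\int e^{-\tp}|v|^2\le3B\int|v|^2.
\end{equation}
Write $\{x_1>0:\tp>1\}=(0,\ell)$, possibly empty. On this interval, \eqref{jensen} below gives $\tp''\ge(6/5)^{-1/2}-e^{-1}>1/2$. Hence $\ell^2\le4\phi_b$. By Poincar\'e's inequality on $(0,\ell)$,
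\[
3B\int|v|^2\le\frac{48B\phi_b}{\pi^2}\int|v'|^2+3eB\int e^{-\tp}|v|^2.
\]
Since $4.8/\pi^2<1/2$ and $0.3e<1$, inequality \eqref{energy} forces $v=0$.
\end{proof}

\section{Estimates for the nonlinear problem}

In this section we assume that there is no mode. For small $\delta>0$, let $\mathscr B_\delta$ be the set of functions $\sigma$ on $[0,\infty)\times\overline\Omega$ such that $\sigma$ and $\nabla\sigma$ are continuous and
\begin{equation}\label{ball}
|\sigma|\le\delta L^2P,\qquad[\sigma]\le\delta(1+\Lambda)P,\qquad\|\nabla^2\sigma(t)\|_\infty\le\gamma(t):=\delta^{1/2}(1+t)^{-7/3}.
\end{equation}
In particular $|\nabla\sigma|\le C\delta(1+\Lambda)P$. For $\sigma\in\mathscr B_\delta$ and $\phi=\tp+\sigma$, we thus have $\partial_1\phi<0$ on the wall. As in \cite{Guo,HV}, this sign prevents singularities at grazing velocities.

Extend $\nabla\phi$ and $f_0$ to $x_1<0$ by their values at $x_1=0$. Let $(X,V)(s)$ be the characteristic through $(x,\xi)$ at time $t$, where $x\in\overline\Omega$. If $X_1(s)\le0$ for some $s<t$, then $V_1(s)>0$, since otherwise the curve would stay in $x_1<0$ afterwards. At all earlier times we then have $X_1<0$ and $V_1>0$. So the curve lies in $\overline\Omega$ during a single time interval ending at $t$, and
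\[
f(t,x,\xi)=f_0(X(0),V(0))
\]
is a Lipschitz solution of the Vlasov equation with the absorbing boundary condition.

Let $\Psi=\nabla\sigma\cdot\nabla_\xi\tilde f$, and set $g_0$ and $\Psi$ equal to zero outside $\overline\Omega$. Differentiating $\tilde f$ along the curve gives
\begin{equation}\label{duh}
g(t,x,\xi)=g_0(X(0),V(0))-\int_0^t\Psi(s,X(s),V(s))\,ds.
\end{equation}
The Poisson equation with its boundary condition is equivalent to $\sigma=\CG R[\sigma]$, where
\begin{equation}\label{defR}
R[\sigma]=K\sigma-\rho+e^{-\tp}(e^{-\sigma}-1+\sigma).
\end{equation}

\begin{proposition}\label{nonlin}
Assume \eqref{data} with $\eps\le1$. If $\delta$ is small and $\sigma\in\mathscr B_\delta$, then
\[
|R[\sigma]|\le C(\eps+\delta^2)P,\qquad |\nabla_{x,\xi}f|\le Ce^{C\sqrt{1+t}}\jb{\xi}^{-4}.
\]
\end{proposition}

We first prove a dispersive estimate valid for all trajectories. We then compare perturbed and unperturbed trajectories for ions that are not too slow. Throughout, $0\le s<t$ and $\tau=t-s$.

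\begin{lemma}\label{disp}
If $X(s)\in\overline\Omega$, then $|V(s)-\xi|\le C$. For every measurable $v\ge0$,
\[
\int_{X(s)\in\overline\Omega}v(X(s))\jb{\xi}^{-4}d\xi\le C\int_\Omega p_\tau(x-y)v(y)\,dy.
\]
The same holds for $(X^0,V^0)$, which is the case $\sigma=0$.
\end{lemma}

\begin{proof}
The quantities $V'$ and $(V_1^2+2\phi_b-2\tp(X_1))^{1/2}$ vary by at most $\int\|\nabla\sigma\|_\infty\le1$. So $|V_1|$ varies by at most $C$. The same is true of $V_1$, since $|V_1|\le C$ throughout if it changes sign. This proves the first claim. It also shows that $\jb{(x-X(s))/\tau}\le C\jb{\xi}$.

Take two characteristics ending at $(x,\xi)$ and $(x,\bar\xi)$, with $\xi\ne\bar\xi$, that both stay in $\overline\Omega$ on $[s,t]$. Let $W=X-\bar X$ and $y=|W|$. Since $\tp$ is convex, $W\cdot\ddot W\ge-\gamma|W|^2$. Hence $\ddot y\ge-\gamma y$ wherever $y>0$.

Let $z$ solve
\[
z(r)=t-r-\int_r^t(r'-r)\gamma(r')z(r')\,dr',
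\]
so that $\ddot z=-\gamma z$. Since $\int_0^\infty r\gamma\,dr\le1/2$, we have $(t-r)/2\le z\le t-r$. Going backward from $t$, as long as $y>0$, the function $\dot yz-y\dot z$ is nondecreasing in $r$ and tends to zero at $t$. So $y/z$ is nonincreasing, and $y/z\ge|\xi-\bar\xi|$. Thus $y$ does not vanish on $[s,t)$, and
\[
|X(s)-\bar X(s)|\ge\frac\tau2|\xi-\bar\xi|.
\]
The change of variables $\xi\mapsto X(s)$ now proves the lemma.
\end{proof}

On the set $\{\xi_1<-(2\tp(x_1))^{1/2}\}$ let $u=(\xi_1^2-2\tp(x_1))^{1/2}$ as before, and put $u=0$ elsewhere. This function is constant along $(X^0,V^0)$. We write $u$ for its value at $(x,\xi)$, and $U(r)$ for its value at $(X,V)(r)$. Define the threshold
\[
u_*=u_*(s)=\Big(\frac\delta{1+s}\Big)^{1/3}.
\]
We shall use the following consequence of the Cauchy-Schwarz inequality:
\begin{equation}\label{CS}
\int_0^t\frac{L(r)^2\,dr}{(1+r)\jb{t-r}}\le C.
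\end{equation}

\begin{lemma}\label{comp}
Suppose that $u\ge u_*$, or that $X(s)\in\overline\Omega$ and $U(s)\ge u_*$. Then, for $s\le r\le t$, we have $u/2\le U(r)\le2u$ and $X_1(r),X_1^0(r)\ge u(t-r)/2$. Moreover,
\[
|X(s)-X^0(s)|+|U(s)-u|+|V'(s)-\xi'|\le\frac{C\delta}{\uu^2(1+s)}.
\]
\end{lemma}

\begin{proof}
While $U>0$, we have
\[
\dot X_1=-w(X_1,U),\qquad U\dot U=-w(X_1,U)\,\partial_1\sigma.
\]
Thus $|\dot U|\le C|\nabla\sigma|/u_*$ as long as $U\ge u_*/2$. Since $\int_s^\infty\|\nabla\sigma\|_\infty\le Cu_*^3$, a continuity argument shows that $U$ varies by at most $Cu_*^2\le u_*/10$ on $[s,t]$. The argument runs backward from $t$ in the first case and forward from $s$ in the second. This gives the first assertions. It also gives
\[
|U(r)-u|+|V'(r)-\xi'|\le\frac C{\uu}\int_r^t|\nabla\sigma(r',X(r'))|\,dr'.
\]
The function $w(y,u)$ is decreasing in $y$ and $1$-Lipschitz in $u$. Hence $\frac d{dr}|X_1-X_1^0|\ge-|U-u|$, and so
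\[
|X(s)-X^0(s)|\le\int_s^t\big(|U-u|+|V'-\xi'|\big)\,dr.
\]
Finally, $\Lambda(r,X(r))\le CL(r)^2/(\uu\jb{t-r})$. The sum to be estimated is therefore at most
\[
\frac{C\delta}{\uu}\int_s^t\frac1{(1+r)^2}\Big(1+\frac{L(r)^2}{\uu\jb{t-r}}\Big)dr.
\]
We conclude by \eqref{CS}.
\end{proof}

\begin{lemma}\label{quad}
It holds that
\[
\int_0^t\int\big|\Psi(s,X(s),V(s))-\Psi(s,X^0(s),V^0(s))\big|\,d\xi ds\le C\delta^2P(t,x).
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Split $\Psi=\Psi_{\rm f}+\Psi_{\rm sl}$, where $\Psi_{\rm f}=\chi(u/u_*(s))\Psi$ as a function on phase space.

By the flatness of $F$, we have $|\Psi_{\rm sl}|\le Cu_*^6\jb{\xi}^{-4}|\nabla\sigma|$. Lemma \ref{disp} and \eqref{semi} bound its contribution along either flow by
\[
C\delta^3P(t,x)\int_0^t(1+s)^{-2}L(s)^2\,ds\le C\delta^3P(t,x).
\]

In the variables $(y,u,\xi')$, we have $\Psi_{\rm f}=\nabla\sigma(s,y)\cdot\mathbf a$, where
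\[
\mathbf a=\chi(u/u_*)\Big(-\frac{w(y_1,u)}u\,\partial_uF,\ \nabla_{\xi'}F\Big).
\]
The function $\mathbf a$ and its first derivatives in $(y_1,u,\xi')$ are $O(\uu^3\jb{u,\xi'}^{-4})$, uniformly in $s$ and $\delta$. By Lemma \ref{haj}, there is a function $\CM(s,\cdot)\ge|\nabla\sigma(s,\cdot)|$ such that
\begin{gather*}
|\nabla\sigma(s,y)-\nabla\sigma(s,\bar y)|\le|y-\bar y|\,\big(\CM(s,y)+\CM(s,\bar y)\big),\\
\|\CM(s)\|_{L^4(\Omega_y)}\le C\delta\,\big((1+\Lambda)P\big)(s,y).
\end{gather*}
If $\Psi_{\rm f}$ is nonzero at time $s$ on either curve, then Lemma \ref{comp} applies. It gives
\[
|\Psi_{\rm f}(s,X,V)-\Psi_{\rm f}(s,X^0,V^0)|\le\frac{C\delta}{1+s}\,\uu\,\jb{\xi}^{-4}\big(\CM(s,X)+\CM(s,X^0)\big).
\]
It also gives $u\le2X_1(s)/\tau$ and $u\le2X_1^0(s)/\tau$. By Lemma \ref{disp}, the contribution of $\Psi_{\rm f}$ is thus at most
\begin{equation}\label{defN}
C\delta\int_0^t\frac{N(s)}{1+s}\,ds,\qquad N(s):=\int_\Omega p_\tau(x-y)\min\Big\{1,\frac{\jb{y_1}}\tau\Big\}\CM(s,y)\,dy.
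\end{equation}

For $\tau\le1$, we use $\|p_\tau\|_{L^{4/3}}\le C\tau^{-3/4}$ on $|y-x|\le1$ and $p_\tau\le Cp_1$ elsewhere. This gives $N(s)\le C\delta\tau^{-3/4}L(s)^2P(t,x)$, whose contribution to \eqref{defN} is at most $C\delta^2P$.

For $\tau\ge1$, the factor multiplying $\CM$ is comparable to a constant on each unit ball. So we may replace $\CM$ by $C\delta(1+\Lambda)P$. Since $\jb{y_1}\Lambda\le CL^2$, the term containing $\Lambda$ contributes at most $C\delta\tau^{-1}L(s)^2P(t,x)$ to $N(s)$. This is controlled by \eqref{CS}. For the other term, we claim that
\begin{equation}\label{gain}
\int p_\tau(x-y)\min\Big\{1,\frac{\jb{y}}\tau\Big\}P(s,y)\,dy\le C\Big(\frac{1+s}{1+t}\Big)^{1/2}P(t,x).
\end{equation}
For $s\ge t/2$ this follows from \eqref{semi}. For $s\le t/2$ we have $\tau\sim1+t$. On $|y|\le\tau$, we use
\[
p_\tau(x-y)\le CP(t,x),\qquad\int\jb{y}^{1/2}P(s,y)\,dy\le C(1+s)^{1/2}.
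\]
On $|y|\ge\tau$, we use $P(s,y)\le C(1+s)\tau^{-1}p_\tau(y)$ and $p_\tau*p_\tau\le CP(t)$. This proves \eqref{gain}.

Since $\int_0^t(1+s)^{-1/2}(1+t)^{-1/2}ds\le2$, the expression \eqref{defN} is at most $C\delta^2P(t,x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonlin}]
By \eqref{data}, Lemma \ref{disp} and \eqref{semi},
\begin{equation}\label{init}
\int|g_0(X(0),V(0))|\,d\xi\le C\eps\,p_t*p_1=C\eps P.
\end{equation}
With \eqref{duh}, \eqref{defK} and Lemma \ref{quad}, this gives $|K\sigma-\rho|\le C(\eps+\delta^2)P$. The last term in \eqref{defR} is at most $C\delta^2L^4P^2\le C\delta^2P$. The first estimate follows.

For the second estimate, note that $f$ vanishes near any point with $X_1(0)<0$. So we need only consider curves that stay in $\overline\Omega$ on $[0,t]$. For these, \eqref{prof}, Lemma \ref{disp} and the equation $\dot V_1=\tp'(X_1)+\partial_1\sigma$ give
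\[
\int_0^t\tp''(X_1)\,dr\le-C\int_0^t\tp'(X_1)\,dr\le C.
\]
Let $W$ be the difference in position between this curve and a nearby one. Then $|\ddot W|\le(\tp''(X_1)+\gamma+o(1))|W|$ as their data at time $t$ approach each other. Apply Gronwall's inequality to $(1+t)^{-1/2}|W|+|\dot W|$. This shows that the pointwise Lipschitz constant of $(x,\xi)\mapsto(X,V)(0)$ is at most $Ce^{C\sqrt{1+t}}$. Since $|\nabla_{x,\xi}f_0|\le C\jb{\xi}^{-4}$, the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
By Proposition \ref{nomode}, it suffices to prove Theorem \ref{thm2}. Take $\delta=C_0\eps$, with $C_0$ large and then $\eps_0$ small.

We first show that $\bar\sigma=\CG R[\sigma]$ belongs to $\mathscr B_\delta$ whenever $\sigma$ does. Propositions \ref{lin} and \ref{nonlin} give the first two bounds in \eqref{ball}, together with $|K\bar\sigma|\le\delta L^2P$. For the third bound, consider
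\[
S:=(1-\Delta)\bar\sigma=R[\sigma]-K\bar\sigma+(1-e^{-\tp})\bar\sigma.
\]
We have $\|S(t)\|_\infty\le C\delta L^2(1+t)^{-3}$. Since $K$ commutes with translations in $x'$, estimate \eqref{volt} shows that $K\sigma$ and $K\bar\sigma$ are bounded in $C^{1/4}$ with respect to $x'$. So, by Proposition \ref{nonlin}, the $C^{1/4}$ seminorm of $S(t)$ in $x'$ is at most $Ce^{C\sqrt{1+t}}$. Lemma \ref{logest}, with $h^{1/4}=\delta(1+t)^{-3}e^{-C\sqrt{1+t}}$, now gives
\[
\|\nabla^2\bar\sigma(t)\|_\infty\le C\delta L^2(1+t)^{-3}\big(\sqrt{1+t}+\log(1/\delta)\big)\le\gamma(t).
\]

Next let $\sigma_1,\sigma_2\in\mathscr B_\delta$ and $t\le T$. Gronwall's inequality for the extended characteristics, \eqref{volt} and \eqref{defR} give
\[
\|(R[\sigma_1]-R[\sigma_2])(t)\|_\infty\le C\delta\|(\sigma_1-\sigma_2)(t)\|_\infty+C_T\int_0^t\|\nabla(\sigma_1-\sigma_2)\|_\infty\,ds.
\]
By \eqref{volt}, the map $\sigma\mapsto\bar\sigma$ is therefore a contraction for the norm $\sup_{t\le T}e^{-\nu t}\|\sigma(t)\|_{W^{1,\infty}}$, if $\nu=\nu(T)$ is large. Its iterates starting from zero converge on every interval $[0,T]$. The bounds \eqref{ball} pass to the limit. We obtain a fixed point in $\mathscr B_\delta$, and hence a global solution.

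The estimates \eqref{dec1} follow from \eqref{ball}, \eqref{defR} and $|K\sigma|\le\delta L^2P$. The first estimate in \eqref{dec2} follows from \eqref{duh}, \eqref{init}, Lemma \ref{disp} and \eqref{semi}. The second follows from \eqref{duh}, because the flow preserves Lebesgue measure and $\|\Psi(s)\|_{L^2\cap L^\infty}\le C\delta L^2(1+s)^{-3/2}$.

Finally, let $(f_1,\phi_1)$ and $(f_2,\phi_2)$ be two solutions on $[0,T]$ with the same data. Put $q(t)=\|\jb{\xi}^4(f_1-f_2)(t)\|_\infty$. The maximum principle for the Poisson equation gives $\|(\phi_1-\phi_2)(t)\|_{W^{1,\infty}}\le C_Tq(t)$. The difference $f_1-f_2$ is transported by the field $\nabla\phi_2$, with zero initial and inflow data and with source $\nabla(\phi_2-\phi_1)\cdot\nabla_\xi f_1$. Hence $q(t)\le C_T\int_0^tq\,ds$, so $q=0$.
\end{proof}

\section{Appendix}

Here we verify Proposition \ref{sheath} and the criterion for \eqref{H2}, and we record two estimates used in Section 3.

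\begin{proof}[Proof of Proposition \ref{sheath}]
The function $\tilde f$ depends only on $\xi_1^2-2\tp$ and $\xi'$ on its support, so it solves the stationary Vlasov equation. It is smooth because $F$ is flat at $u=0$. Its density is $n(\tp)$, where Jensen's inequality gives
\begin{equation}\label{jensen}
1\ge n(\phi):=\int\frac{\mu\,d\xi}{\sqrt{1+2\phi/\xi_1^2}}\ge(1+2B\phi)^{-1/2}\ge e^{-B\phi}.
\end{equation}
Since $B<1$, we have $c\phi\le n(\phi)-e^{-\phi}\le\phi$ on $[0,\phi_b]$. Define $\tp$ by
\[
\tp'=-\Big(2\int_0^{\tp}(n(\phi)-e^{-\phi})\,d\phi\Big)^{1/2},\qquad\tp(0)=\phi_b.
\]
Then $\tp''=n(\tp)-e^{-\tp}$, and \eqref{prof} holds.
\end{proof}

The next lemma adapts the classical argument for single-humped distributions \cite{Penrose}.

\begin{lemma}\label{logc}
Let $\mu$ satisfy \eqref{H1} and be positive and log-concave on $\{\xi_1<0\}$. Then \eqref{H2} holds if and only if $B<1$.
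\end{lemma}

\begin{proof}
Necessity follows from $Z(0,e_1)=-B$. For sufficiency, let $\mu_\omega$ be the marginal of $\mu$ in the direction $\omega$. Marginals of log-concave functions are log-concave \cite{Prekopa}. So if $v_0$ is a maximum point of $\mu_\omega$, then $(v-v_0)\mu_\omega'(v)\le0$. With $\zeta=iz$,
\[
Z(z,\omega)=-\int\frac{\mu_\omega(v)}{(v-\zeta)^2}\,dv=-\int\frac{\mu_\omega'(v)}{v-\zeta}\,dv,
\]
understood as a boundary value when $\zeta$ is real. Suppose that $Z$ is real.

If $\operatorname{Im}\zeta>0$, then $\int\mu_\omega'|v-\zeta|^{-2}dv=0$. Hence $Z=-\int(v-v_0)\mu_\omega'|v-\zeta|^{-2}dv\ge0$.

If $\zeta$ is real, then $\mu_\omega'(\zeta)=0$. When $\mu_\omega(\zeta)>0$, the point $\zeta$ is a maximum point, and again $Z\ge0$. Otherwise $\omega=\pm e_1$ and $\pm\zeta\ge0$, so that $Z\ge-B>-1$.
\end{proof}

\begin{lemma}\label{haj}
Let $v\in W^{1,4}_{\rm loc}(\overline\Omega)$ be continuous. There is a function $\CM\ge|v|$ such that
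\[
|v(x)-v(y)|\le|x-y|(\CM(x)+\CM(y)),\qquad\|\CM\|_{L^4(\Omega_x)}\le C\|v\|_{W^{1,4}(\Omega\cap\{|y-x|<3\})}.
\]
\end{lemma}

\begin{proof}
Extend $v$ evenly, and let $M$ be the maximal function of $|\nabla v|$ over balls of radius at most $2$. The standard pointwise inequality for Sobolev functions (see \cite{Hajlasz}) states that $|v(x)-v(y)|\le C|x-y|(M(x)+M(y))$ for $|x-y|\le1$. Take $\CM=|v|+CM$ and apply the maximal theorem.
\end{proof}

\begin{lemma}\label{logest}
Let $v$ be the bounded solution of $(1-\Delta)v=S$ in $\Omega$ with $v|_{x_1=0}=0$. Suppose that $|S(x_1,x')-S(x_1,y')|\le M|x'-y'|^{1/4}$. Then, for $0<h\le1$,
\[
\|\nabla^2v\|_\infty\le C\|S\|_\infty\log(2/h)+CMh^{1/4}.
\]
\end{lemma}

\begin{proof}
Extend $S$ to be odd in $x_1$, so that $v=Y*S$. By mollification we may assume that $S$ is smooth in $x'$. Let $\chi_h$ be a cutoff to $|y|\le h$, and consider $\partial_i\partial_jv$ with $j\in\{2,3\}$. The kernel $\partial_i\partial_j((1-\chi_h)Y)$ has $L^1$ norm at most $C\log(2/h)$. Integrating by parts on each plane $y_1=\text{const}\ne0$, we write the remaining term as
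\[
\int\partial_i\partial_j(\chi_hY)(y)\,\big(S(x-y)-S(x_1-y_1,x')\big)\,dy.
\]
This is at most $CM\int_{|y|\le h}|y|^{-11/4}dy\le CMh^{1/4}$. The derivative $\partial_1^2v$ is then bounded by the equation.
\end{proof}

\end{document}
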